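# A short proof that subcritical cocycles are almost reducible

Claude

*Autonomous unpublished manuscript*

**Abstract.** Avila proved that a subcritical analytic one-frequency $\mathrm{SL}(2,\mathbb R)$ cocycle with exponentially Liouville frequency is almost reducible. He later treated the remaining irrational frequencies by a different method. We give a short, self-contained proof that covers all frequencies at once. We factor an almost invariant Hermitian metric on the boundary of the strip and apply the maximum principle. The only prerequisites are textbook facts about the Hardy space of the disc.

## 1. Introduction

Write
$$
S_h=\{z\in\mathbb C:|\operatorname{Im}z|<h\},\qquad \|F\|_h=\sup_{z\in S_h}\|F(z)\|,\qquad
R_\theta=\begin{pmatrix}\cos2\pi\theta&-\sin2\pi\theta\\ \sin2\pi\theta&\cos2\pi\theta\end{pmatrix},
$$
where $\|\cdot\|$ is the operator norm. Let $\mathcal G_h$ be the set of bounded holomorphic maps $S_h\to\mathrm{SL}(2,\mathbb C)$ that are real on $\mathbb R$. Its elements **need not be periodic**. It is invariant under real translations, and it is a group because $\|X^{-1}\|=\|X\|$ for $X\in\mathrm{SL}(2,\mathbb C)$.

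A *cocycle* is a pair $(\alpha,A)$, where $\alpha\in\mathbb R$ and $A\in\mathcal G_{h_0}$ is $1$-periodic, for some $h_0>0$. Its iterates $A_n$, $n\in\mathbb Z$, are determined by
$$
A_0=I,\qquad A_{n+1}(z)=A_n(z+\alpha)A(z).
$$
Since $A_{-n}(z)=A_n(z-n\alpha)^{-1}$, we have $\|A_{-n}\|_h=\|A_n\|_h$.

Following [1], the cocycle is *subcritical* on $S_{h_0}$ if $\frac1n\ln\|A_n\|_{h_0}\to0$. It is *almost reducible* if there are analytic maps $B_j:\mathbb R/\mathbb Z\to\mathrm{PSL}(2,\mathbb R)$, holomorphic on a common strip, such that $B_j(z+\alpha)A(z)B_j(z)^{-1}$ converges to a constant uniformly on that strip.

### Previous results

The Almost Reducibility Conjecture, which originates in work of Avila and Jitomirskaya [4], says that subcritical cocycles with irrational frequency are almost reducible. Its known proof splits according to $\beta(\alpha)=\limsup q_n^{-1}\ln q_{n+1}$, where the $q_n$ are the continued fraction denominators of $\alpha$.

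* The exponentially Liouville case $\beta(\alpha)>0$ is the main theorem of Avila's paper [1, Theorem 1.1]. The proof replaces $\alpha$ by a rational $p/q$. It treats separately the cases where $A_q$ is elliptic, hyperbolic, nearly parabolic, or close to $\pm I$. It uses a quantitative corona theorem, a zero-counting construction of holomorphic eigenvectors, and Lagrange interpolation. I know of no simpler earlier proof of this theorem.
* The case $\beta(\alpha)=0$ is also due to Avila [2]. That proof uses his global theory [3], estimates of Bourgain and Jitomirskaya [6], and a Brownian motion argument.
* For Schrödinger cocycles with trigonometric polynomial potential and $\beta(\alpha)=0$, Ge [9] gave a different proof, by Aubry duality and almost localization.

### What is new

We prove the following theorem by one argument, with no case distinctions and no use of the arithmetic of $\alpha$.

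**Theorem 1.** *Let $\alpha\in\mathbb R$, let $(\alpha,A)$ be subcritical on $S_{h_0}$, and let $0<r<h_0$. Then there are $1$-periodic maps $B_j\in\mathcal G_r$ and a constant $R\in\mathrm{SO}(2,\mathbb R)$ such that*
$$
\|B_j(\cdot+\alpha)\,A\,B_j^{-1}-R\|_r\longrightarrow0 .
$$

This contains [1, Theorem 1.1], and in fact the whole conjecture as stated above. It follows from an explicit estimate.

**Theorem 2.** *Let $(\alpha,A)$ be a cocycle with $A\in\mathcal G_{h_0}$. Let $0<r<h<h_0$ and $\delta>0$, and suppose that*
$$
M:=\sum_{n\in\mathbb Z}e^{-\delta|n|}\,\|A_n\|_h^2<\infty .
$$
*Then there are a $1$-periodic $B\in\mathcal G_h$ and a constant $R\in\mathrm{SO}(2,\mathbb R)$ such that*
$$
\|B\|_h\le e^{\pi h}M^{1/4},\qquad
\|B(\cdot+\alpha)\,A\,B^{-1}-R\|_r\le C(r,h)\sinh\delta ,
$$
*where $C(r,h)$ depends only on $r$ and $h$.*

*Theorem 2 implies Theorem 1.* Fix $h\in(r,h_0)$. Subcriticality makes $M$ finite for every $\delta>0$. Take $\delta=1/j$, and pass to a subsequence along which the rotations converge. ∎

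Sections 2 and 3 contain the entire proof of Theorem 2. Section 4 is not needed for it. There we recover exponential bounds at Liouville scales, as in [1], and extend the argument to $\mathrm{GL}(d,\mathbb C)$.

### The idea and its sources

Subexponential growth gives a Hermitian metric $H$ that the cocycle almost preserves. This is the Lyapunov metric of Pesin theory. In the continuous category, Bochi and Navas [5] showed that subexponential cocycles can be conjugated close to isometric ones. The obvious conjugacy $H^{1/2}$, however, is not holomorphic.

We instead solve $\Phi^*\Phi=H$ *only on the two boundary lines of the strip*, with $\Phi$ holomorphic and invertible inside. By the maximum principle, the cocycle conjugated by $\Phi$ is almost unitary on the whole strip. An almost unitary holomorphic map is almost constant. Finally, $\Phi$ fails to be periodic only by a constant rotation, which is easily removed.

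The factorization is classical. It is due to Wiener and Masani [13] and to Helson and Lowdenslager [11], and we include the standard Hilbert space proof of the easy case that we need. Its interpretation as a Dirichlet problem for Hermitian metrics appears in Coifman and Semmes [7] and in Donaldson [8]. To my knowledge, its use to prove almost reducibility is new.

## 2. Two lemmas on holomorphic matrices

The function
$$
w=w(z)=\tanh\frac{\pi z}{4h}
$$
maps $S_h$ conformally onto the unit disc $\mathbb D$ and commutes with complex conjugation. It extends conformally across the two lines of $\partial S_h$ and maps them onto $\partial\mathbb D\setminus\{\pm1\}$. We prove both lemmas in the coordinate $w$. Integrals are over $\partial\mathbb D$, with respect to normalized arc length.

We use the following standard facts [12, Chapter 17]. The Hardy space $\mathcal H^2$ consists of the power series $f=\sum_{n\ge0}c_nw^n$ with $\sum|c_n|^2<\infty$, and it contains all bounded holomorphic functions on $\mathbb D$. Each $f\in\mathcal H^2$ has nontangential boundary values almost everywhere, satisfies $\int|f|^2=\sum|c_n|^2$, and is the Poisson integral of its boundary values. The last fact gives the **maximum principle**: if a matrix function with entries in $\mathcal H^2$ has norm at most $c$ almost everywhere on the boundary, then it has norm at most $c$ inside.

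**Lemma 3 (factorization).** *Let $H$ be a bounded measurable function on $\partial S_h$ whose values are positive definite Hermitian $2\times2$ matrices. Assume that $\det H=1$ and $H(\bar z)=\overline{H(z)}$. Then there is $\Phi\in\mathcal G_h$ with $\Phi^*\Phi=H$ almost everywhere on $\partial S_h$.*

*Proof.* Both $H$ and $H^{-1}$ are bounded. So the inner product
$$
\langle f,g\rangle=\int g^*Hf
$$
defines an equivalent norm on the $\mathbb C^2$-valued Hardy space. Call the resulting Hilbert space $\mathcal X$.

Multiplication by $w$ is an isometry of $\mathcal X$, with closed range $w\mathcal X=\{f:f(0)=0\}$. Let $\mathcal K$ be the orthogonal complement of this range. Evaluation at $0$ is an isomorphism $\mathcal K\to\mathbb C^2$. Let $k_1,k_2\in\mathcal K$ correspond to the standard basis, and apply Gram–Schmidt to get an orthonormal basis $f_1,f_2$ of $\mathcal K$. Let $F$ be the matrix with columns $f_1,f_2$. Then $F(0)$ is triangular with positive diagonal.

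The vectors $w^nf_j$, for $n\ge0$ and $j=1,2$, are orthonormal in $\mathcal X$. They are also complete. Indeed, if $f$ is orthogonal to all of them, then $f\perp\mathcal K$, so $f=wg$, and $g$ is again orthogonal to all of them. Hence $f$ vanishes to infinite order at $0$, and $f=0$.

Orthonormality says that
$$
\int F^*HF=I,\qquad \int w^n\,F^*HF=0\quad(n\ge1).
$$
Taking adjoints gives the second identity for $n\le-1$ as well. The integrable function $F^*HF$ therefore has the same Fourier coefficients as $I$, so
$$
F^*HF=I\quad\text{a.e. on }\partial\mathbb D. \tag{1}
$$

By (1) and the maximum principle, $F$ is bounded, and $g\mapsto Fg$ is an isometry from the unweighted Hardy space into $\mathcal X$. Its range is closed and contains every $w^nf_j$, so it is onto. In particular, $F\Phi=I$ for some matrix $\Phi$ with entries in $\mathcal H^2$. Now (1) gives $\Phi^*\Phi=H$ almost everywhere on the boundary, so $\Phi$ is bounded too.

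It remains to check the determinant and reality. The bounded holomorphic functions $\det\Phi$ and $\det F=1/\det\Phi$ have modulus $1$ almost everywhere on the boundary. Both therefore have modulus at most $1$ inside, so $\det\Phi$ is a constant of modulus $1$. It equals $1$ because $\det F(0)>0$.

Finally, put $f^\#(w)=\overline{f(\bar w)}$. The symmetry of $H$ gives $\langle f^\#,g^\#\rangle=\overline{\langle f,g\rangle}$. Since $\#$ preserves $w\mathcal X$, it preserves $\mathcal K$. Comparing values at $0$ gives $k_j^\#=k_j$. Hence the Gram–Schmidt coefficients are real, and $f_j^\#=f_j$. So $F$ and $\Phi$ are real on $(-1,1)$. ∎

**Lemma 4 (almost unitary implies almost constant).** *Let $G\in\mathcal G_h$ satisfy $\|G\|_h\le e^\delta$, where $\delta\ge0$. Then there is $V\in\mathrm{SO}(2,\mathbb R)$ such that*
$$
\|G(z)-V\|\le\frac{2\sinh\delta}{\sqrt{1-|w(z)|^2}}\qquad(z\in S_h).
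$$
*In particular, if $\delta=0$ then $G$ is a constant rotation.*

*Proof.* Take the polar decomposition $G(0)=VP$, with $V\in\mathrm{SO}(2,\mathbb R)$ and $P$ positive definite. Since $\det P=1$, we have $\operatorname{tr}P\ge2$.

Let $|\cdot|$ denote the Hilbert–Schmidt norm. At each point the singular values of $G$ are $s$ and $s^{-1}$ with $1\le s\le e^\delta$, so $|G|^2\le2\cosh2\delta$. Write $G-V=\sum_{n\ge0}c_nw^n$. Since $\int G=G(0)$,
$$
\sum_{n\ge0}|c_n|^2=\int|G-V|^2=\int|G|^2-2\operatorname{tr}P+2\le2\cosh2\delta-2=4\sinh^2\delta .
$$
Now apply the Cauchy–Schwarz inequality to $\sum c_nw^n$. ∎

## 3. Proof of Theorem 2

**Step 1: an almost invariant metric.** For $z\in\partial S_h$ put
$$
Q(z)=\sum_{n\in\mathbb Z}e^{-\delta|n|}A_n(z)^*A_n(z).
$$
The series converges uniformly, and $I\le Q\le MI$ as Hermitian forms. Also $Q(z+1)=Q(z)$ and $Q(\bar z)=\overline{Q(z)}$. Since $A_n(z+\alpha)A(z)=A_{n+1}(z)$, shifting the index gives
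$$
e^{-\delta}Q(z)\le A(z)^*Q(z+\alpha)A(z)\le e^{\delta}Q(z). \tag{2}
$$
Taking determinants in the left inequality gives $\det Q(z+\alpha)\ge e^{-2\delta}\det Q(z)$. Hence $H=Q/\sqrt{\det Q}$ satisfies
$$
A(z)^*H(z+\alpha)A(z)\le e^{2\delta}H(z),\qquad H(z+1)=H(z). \tag{3}
$$
If $\lambda_1\ge\lambda_2$ are the eigenvalues of $Q(z)$, then $\|H(z)\|=\sqrt{\lambda_1/\lambda_2}\le M^{1/2}$.

**Step 2: a holomorphic conjugacy.** Lemma 3 gives $\Phi\in\mathcal G_h$ with $\Phi^*\Phi=H$ almost everywhere on $\partial S_h$. By the maximum principle, $\|\Phi\|_h\le M^{1/4}$. Define two elements of $\mathcal G_h$ by
$$
G(z)=\Phi(z+\alpha)A(z)\Phi(z)^{-1},\qquad U(z)=\Phi(z+1)\Phi(z)^{-1}.
$$
Real translations preserve $\partial S_h$ and its null sets. So (3) says that $G^*G\le e^{2\delta}I$ and $U^*U=I$ almost everywhere on $\partial S_h$. By the maximum principle,
$$
\|G\|_h\le e^\delta,\qquad\|U\|_h\le1 .
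$$
Apply Lemma 4 to both maps. It shows that $U$ is a constant rotation $R_\theta$, where we may take $|\theta|\le\frac12$. It also gives a rotation $V$ with
$$
\|G(z)-V\|\le\frac{2\sinh\delta}{\sqrt{1-|w(z)|^2}}\qquad(z\in S_h). \tag{4}
$$

**Step 3: restoring periodicity.** Put
$$
B(z)=R_{-\theta z}\,\Phi(z),\qquad R=R_{-\theta\alpha}V .
$$
Since $\Phi(z+1)=R_\theta\Phi(z)$, the map $B$ is $1$-periodic. Since $\|R_\zeta\|=e^{2\pi|\operatorname{Im}\zeta|}$ for $\zeta\in\mathbb C$, we have $B\in\mathcal G_h$ and $\|B\|_h\le e^{\pi h}M^{1/4}$.

The rotation $V$ commutes with every $R_\zeta$, so
$$
B(z+\alpha)A(z)B(z)^{-1}-R=R_{-\theta(z+\alpha)}\,\bigl(G(z)-V\bigr)\,R_{\theta z}.
$$
The left side is $1$-periodic. It is therefore enough to bound it on the compact rectangle
$$
\Omega=\{|\operatorname{Re}z|\le\tfrac12,\ |\operatorname{Im}z|\le r\}\subset S_h .
$$
By (4), its norm there is at most $C(r,h)\sinh\delta$, where
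$$
C(r,h)=2e^{2\pi r}\max_{z\in\Omega}\bigl(1-|w(z)|^2\bigr)^{-1/2}<\infty .
$$
This proves Theorem 2, and with it Theorem 1. ∎

## 4. Two complements

### Exponential bounds at Liouville scales

The proof in [1] also gives an exponentially small error, with a conjugacy of controlled size, at each very good rational approximation of $\alpha$. Such bounds follow from Theorem 2 as well.

**Proposition 5.** *Let $(\alpha,A)$ be subcritical on $S_{h_0}$. Let $0<r<h_0$, $b>0$ and $0<2\eta<\min\{b,\pi(h_0-r)\}$. If $p/q$ is in lowest terms, $|\alpha-p/q|\le e^{-bq}$, and $q$ is large enough, then there are a $1$-periodic $B\in\mathcal G_r$ and $R\in\mathrm{SO}(2,\mathbb R)$ with*
$$
\|B\|_r\le e^{\eta q},\qquad\|B(\cdot+\alpha)AB^{-1}-R\|_r\le e^{-\eta q}.
$$

*Proof.* Fix $c$ with $2\eta<c<\min\{b,\pi(h_0-r)\}$, and put
$$
h=\tfrac12(r+h_0),\qquad \varepsilon=e^{-cq},\qquad K=\max_{0\le k\le q}\|A_k\|_{h_0}=e^{o(q)},\qquad t=\operatorname{tr}A_q .
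$$

We have $A_q(z+\alpha)=A(z+q\alpha)A_q(z)A(z)^{-1}$ and $|q\alpha-p|\le qe^{-bq}$. Cauchy's estimates therefore give $t(z+p/q)-t(z)=O(Kqe^{-bq})$ on $S_h$. So on $S_h$ the function $t$ is within $O(Kq^2e^{-bq})$ of the average $\frac1q\sum_{j=0}^{q-1}t(z+jp/q)$.

This average is $1/q$-periodic and bounded by $2K$ on $S_{h_0}$. Its Fourier series shows that on $S_h$ it is within $O(Ke^{-2\pi(h_0-h)q})$ of a real constant $t_0$. Moreover $A_q+A_q^{-1}=tI$, and on $S_h$
$$
A_{-q}(z)=A_q(z-q\alpha)^{-1}=A_q(z)^{-1}+O(Kqe^{-bq}).
$$
For large $q$ we conclude that
$$
\|A_q+A_{-q}-t_0I\|_h\le\varepsilon .
$$

Fix $z\in S_h$ and put $X_m=A_{mq}(z)$. Since $X_{m\pm1}=A_{\pm q}(z+mq\alpha)X_m$,
$$
\|X_{m+1}+X_{m-1}-t_0X_m\|\le\varepsilon\|X_m\|\qquad(m\in\mathbb Z).
$$
For each $\sigma>0$, subcriticality implies that $e^{-\sigma|m|}\|X_m\|$ attains its maximum. At a maximizing $m$ the last inequality gives $|t_0|\le2e^\sigma+\varepsilon$. Thus $|t_0|\le2+\varepsilon$, and for some real $\varphi$
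$$
X_{m+1}+X_{m-1}=2\cos\varphi\,X_m+E_m,\qquad\|E_m\|\le2\varepsilon\|X_m\| .
$$

Let $u_m=\sin m\varphi/\sin\varphi$, extended by continuity in $\varphi$, so that $|u_m|\le m$ for $m\ge0$. For $m\ge1$,
$$
X_m=u_mX_1-u_{m-1}I+\sum_{k=1}^{m-1}u_{m-k}E_k,
\qquad\text{so}\qquad
\|X_m\|\le2Km+2\varepsilon\sum_{k=1}^{m-1}(m-k)\|X_k\| .
$$
The corresponding equality is solved by $2K\sinh(m\gamma)/\sinh\gamma$, where $\cosh\gamma=1+\varepsilon$ and $0<\gamma\le\sqrt{2\varepsilon}$. By induction this solution bounds $\|X_m\|$, so $\|X_m\|\le2Kme^{\gamma m}$. Therefore
$$
\|A_n\|_h\le2K^2(1+|n|)e^{\gamma|n|}\qquad(n\in\mathbb Z).
$$

Apply Theorem 2 with $\delta$ defined by $C(r,h)\sinh\delta=e^{-\eta q}$. Since $c>2\eta$, we have $\gamma=o(\delta)$, so $M=O(K^4\delta^{-3})$. Hence $\|B\|_h=O(K\delta^{-3/4})$, which is at most $e^{\eta q}$ for large $q$. ∎

### Higher dimension

Ge, Jitomirskaya and You [10] recently used renormalization to prove almost reducibility for subcritical unitary cocycles arising from Aubry duality. If complex conjugacies are allowed, our argument applies in every dimension.

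**Proposition 6.** *Let $\alpha\in\mathbb R$, and let $A:S_{h_0}\to\mathrm{GL}(d,\mathbb C)$ be holomorphic and $1$-periodic, with $\ln\|A_n\|_{h_0}=o(|n|)$ as $n\to\pm\infty$. For each $0<r<h_0$ there are $1$-periodic holomorphic maps $B_j:S_r\to\mathrm{GL}(d,\mathbb C)$ such that $B_j(\cdot+\alpha)AB_j^{-1}$ converges uniformly on $S_r$ to a constant unitary matrix.*

*Proof.* Fix $h\in(r,h_0)$ and define $Q$ as in Step 1, with $\delta=1/j$. The proof of Lemma 3, without its last two paragraphs, works in any dimension and uses only that the weight and its inverse are bounded. It gives $\Phi_j$, bounded and holomorphic on $S_h$ together with its inverse, such that $\Phi_j^*\Phi_j=Q$ almost everywhere on $\partial S_h$.

Define $G_j$ and $U_j$ as in Step 2. By (2), the periodicity of $Q$, and the maximum principle,
$$
\|G_j^{\pm1}\|_h\le e^{1/(2j)},\qquad\|U_j^{\pm1}\|_h\le1 .
$$
A holomorphic map with unitary values is constant, because its adjoint is also holomorphic. So each $U_j$ is a constant unitary matrix. By Montel's theorem, along a subsequence $G_j$ converges locally uniformly to a constant unitary matrix $V$, and $U_j$ converges to a unitary matrix $U$. The identity $G_j(z+1)=U_jG_j(z)U_j^{-1}$ gives $UV=VU$.

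Choose a branch of the logarithm whose cut avoids the spectrum of $U$. For large $j$ put $Y_j=\log U_j$. Then $Y_j\to Y=\log U$, which is skew-Hermitian and commutes with $V$. The maps $B_j(z)=e^{-zY_j}\Phi_j(z)$ are $1$-periodic, and
$$
B_j(z+\alpha)A(z)B_j(z)^{-1}=e^{-(z+\alpha)Y_j}G_j(z)e^{zY_j}\longrightarrow e^{-\alpha Y}V
$$
locally uniformly on $S_h$. By periodicity the convergence is uniform on $S_r$. ∎
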